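\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\theoremstyle{plain}
\newtheorem{tma}{Theorem}
\newtheorem{corolario}[tma]{Corollary}
\newtheorem{lemma}[tma]{Lemma}
\newtheorem{prop}[tma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[tma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[tma]{Remark}

\begin{document}

\title[The critical set of an infinity harmonic function]{The critical set of an infinity harmonic function has codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical set of a nonconstant viscosity solution of
$$-\Delta_\infty u=0$$
in a domain of $\R^n$ has, locally, upper Minkowski dimension at most $n-2$. This is optimal for every $n\ge2$. We also bound the $(n-1)$-dimensional measure of all level sets in terms of a doubling ratio of $u$, and we obtain Sard's theorem in $\R^3$. The results apply to the continuous values of Tug-of-War games. The proof replaces Almgren's frequency by a two-point comparison with the homogeneous planar solutions of Aronsson.
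\end{abstract}

\maketitle

\section{Introduction}

In the Tug-of-War game of Peres, Schramm, Sheffield and Wilson \cite{PSSW}, two players toss a coin for the right to move a token a short distance inside a domain $\Omega\subset\R^n$. The game stops on a part $\Gamma_D$ of the boundary, where one player pays the other an amount $F$. As the step tends to zero, the values of the game converge. Charro, Garc\'{\i}a Azorero and Rossi \cite{CGR} showed that, when the remaining part $\Gamma_N$ of the boundary is $C^1$, the limit is a viscosity solution of
\begin{equation}\label{mixed}
\left\{
\begin{array}{ll}
-\Delta_\infty u=0\quad&\text{in }\Omega,\\[2pt]
\partial u/\partial n=0&\text{on }\Gamma_N,\\[2pt]
u=F&\text{on }\Gamma_D.
\end{array}\right.
\end{equation}
We write $\Delta_\infty u=\langle D^2u\,Du,Du\rangle$, and call the continuous viscosity solutions of the first equation \emph{infinity harmonic}. The normalized operator used in \cite{CGR,PSSW} has the same solutions.

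Where $Du\ne0$, the players pull in the directions $\pm Du$, and the equation says that $u$ has zero second derivative along that line. On the \emph{critical set}
$$\cC=\{x:\ Du(x)=0\}$$
there is no such line, and the operator of the game needs a separate definition. Our purpose is to find how large $\cC$ can be.

A nonconstant $C^2$ solution has no critical points, by Aronsson \cite{A68} in the plane and Yu \cite{Yu} in general. Viscosity solutions do have them: for Aronsson's function
\begin{equation}\label{example}
u(x)=|x_1|^{4/3}-|x_2|^{4/3},
\end{equation}
$\cC$ is a plane of dimension $n-2$. In two dimensions, solutions are $C^1$ \cite{Savin} and $C^{1,\beta}$ \cite{ESa}, and Xu \cite{Xu} has recently developed a structure theory that gives $C^{1,1/3}$ regularity. In higher dimensions they are everywhere differentiable \cite{ESm}, and a recent preprint \cite{OAI} proves the following.

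\medskip
\noindent\textbf{Gradient estimate} (\cite[Theorem 1]{OAI} for $n\ge3$, \cite{ESa} for $n=2$). \emph{There are $\beta\in(0,1)$ and $C$, depending only on $n$, such that every bounded infinity harmonic function in $B_1\subset\R^n$ is $C^{1,\beta}$ in $B_{1/2}$, with}
\begin{equation}\label{holder}
\|Du\|_{L^\infty(B_{1/2})}+[Du]_{C^{0,\beta}(B_{1/2})}\le C\osc_{B_1}u .
\end{equation}

For linear elliptic equations, the size of level sets and critical sets is well understood; see \cite{HS,HHL,CNV,NV}. That theory rests on linearity and on Almgren's monotone frequency, and neither is available here. We have found no bound in the literature for the size of $\cC$ when $n\ge3$. Our main result is the following.

\begin{tma}\label{main}
Let $n\ge2$, and let $u$ be bounded, nonconstant and infinity harmonic in $B_2\subset\R^n$, with $\osc_{B_2}u\le\Lambda\osc_{B_1}u$.
\begin{enumerate}
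\item[i)] For every $\varepsilon>0$ and $0<r<1$, the set $\cC\cap\overline B_1$ can be covered by
$$C(n,\Lambda,\varepsilon)\,r^{-(n-2)-\varepsilon}$$
balls of radius $r$. In particular, its upper Minkowski dimension is at most $n-2$.
\item[ii)] For every $t\in\R$,
$$\mathcal H^{n-1}\big(\{u=t\}\cap B_1\big)\le C(n,\Lambda).$$
\end{enumerate}
\end{tma}

By \eqref{example}, the dimension $n-2$ cannot be lowered.

\begin{corolario}\label{cor}
Let $u$ be nonconstant and infinity harmonic in a connected open set $\Omega\subset\R^n$. Then $\cC$ is relatively closed and has Hausdorff dimension at most $n-2$. Every level set has locally finite $\mathcal H^{n-1}$ measure, and is a $C^{1,\beta}$ hypersurface away from $\cC$. If $n=3$, then $u(\cC)$ has Lebesgue measure zero.

If $u$ solves \eqref{mixed}, these conclusions hold up to every relatively open flat portion of $\Gamma_N$ which has $\Omega$ on one side.
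\end{corolario}

\begin{remark}\label{rem}
We do not prove that $\cC$ is rectifiable or that it has locally finite $\mathcal H^{n-2}$ measure.

For part i), the estimate \eqref{holder} is used only to obtain inequality \eqref{lower} below. Without \cite{OAI}, our proof still gives part i) for the set of points $x$ such that $u(x+h)-u(x)=O(|h|^{1+\beta})$, for any fixed $\beta>0$, with a constant that also depends on $\beta$. Indeed, at those points \eqref{lower}, with $\beta/2$ in place of $\beta$, follows from \eqref{three} by letting the smallest radius tend to zero.
\end{remark}

The proof has three ingredients. First, we compare $u(x)-u(y)$ with a function $W(x,y)$ built from a homogeneous planar solution. Second, we deduce that, around a critical point and at most scales, the oscillation of $u$ is close to an exact power of the radius. Third, the equality case of the comparison shows that exact growth is attained along two rays that are not collinear. Each ray confines the other such critical points to a half-space, and the two constraints together remove two dimensions.

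The planar solutions and their hodograph form are due to Aronsson \cite{A84}. Two-point maximum principles with low dimensional models come from the work of Ishii and Lions \cite{IL}, Kr\"oger \cite{Kr}, and Andrews and Clutterbuck (see \cite{And}). Relations between the extreme values of an infinity harmonic function on concentric balls were studied by Bhattacharya \cite{Bh}. We also use Bony's propagation argument \cite{Bony}, invariant measures for rescalings in the spirit of Furstenberg \cite{Fu}, the classical argument for singular points of convex sets \cite{AK}, and the covering scheme of Cheeger, Naber and Valtorta \cite{CNV}.

Section 2 contains the comparison, and Section 3 derives a doubling property from it. In Section 4 we study exact growth. Theorem \ref{main} and Corollary \ref{cor} are proved in Section 5.

\section{Infinity harmonic functions enjoy a two-point comparison with planar solutions}

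Throughout the paper we write
$$\omega(x,r)=\max_{\overline B_r(x)}|u-u(x)|,$$
and $\omega(r)$ when the center is clear. We use the following standard facts \cite{CEG,ACJ}. The maximum is attained on the sphere. The quotient $\omega(x,r)/r$ is nondecreasing in $r$. The Lipschitz constant of $u$ in $\overline B_{r/2}(x)$ is at most $4\omega(x,r)/r$. Locally uniform limits of infinity harmonic functions are infinity harmonic.

The equation will enter in one further way. If $\Phi$ is $C^2$ and $u(x)-u(y)-\Phi(x,y)$ has a local maximum, then at that pair
\begin{equation}\label{visc}
D^2\Phi(\Xi,\Xi)\ge0\quad\text{for}\quad \Xi=(\lambda_1D_x\Phi,\,-\lambda_2D_y\Phi),\qquad\lambda_1,\lambda_2\in\R.
\end{equation}
Indeed, the theorem on sums \cite[Theorem 3.2]{CIL} gives, for each $\delta>0$, matrices with $\operatorname{diag}(X,-Y)\le D^2\Phi+\delta(D^2\Phi)^2$. The equation gives $X(D_x\Phi,D_x\Phi)\ge0\ge Y(D_y\Phi,D_y\Phi)$. We evaluate at $\Xi$ and let $\delta\to0$.

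\medskip

Let us now describe the planar solutions. Fix $\gamma>1$, and set
$$k=\sqrt{\frac{\gamma}{\gamma-1}}>1,\qquad\theta=\theta(\gamma)=\pi\Big(1-\frac1k\Big)\in(0,\pi).$$
For $\rho>0$ and $0\le s\le\pi$ define, in complex notation,
$$
X(\rho,s)=\rho^{k^2-1}e^{-is/k}\Big(\cos s+\frac ik\sin s\Big),\qquad V(X(\rho,s))=\rho^{k^2}\cos s .
$$
Write $X=re^{i\alpha}$ and $m=\cos^2s+k^{-2}\sin^2s$. Then
$$r=\rho^{k^2-1}\sqrt m,\qquad\frac{d\alpha}{ds}=\frac{\sin^2s}{k\gamma m},$$
and $\alpha$ increases from $0$ to $\theta$. Hence $V=r^\gamma f(\alpha)$ is well defined on the sector $0\le\alpha\le\theta$. Here $f(0)=1$ and $f(\theta-\alpha)=-f(\alpha)$. Differentiating, we find
\begin{equation}\label{model}
\begin{gathered}
\partial_sX=-\gamma^{-1}\rho^{k^2-1}\sin s\,e^{-is/k},\qquad DV=\gamma\rho\,e^{-is/k},\\
L:=-\partial_\alpha V=\frac\gamma k\rho^{k^2}\sin s .
\end{gathered}
\end{equation}
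Thus the curves on which $\rho$ is constant are gradient lines of $V$, and $|DV|$ is constant along them. Also $-f'=(\gamma/k)m^{-\gamma/2}\sin s$ is positive in $(0,\theta)$ and vanishes at the endpoints, and
\begin{equation}\label{logconc}
\frac{d}{d\alpha}\log|f'|=k\gamma\cot s\,\big(\cot^2s+1+k^{-2}\big).
\end{equation}
The right-hand side has negative derivative, so $\log|f'|$ has negative second derivative.

\begin{defi}
For $x,y\in\R^n$, let $r_1=|x|$ and $r_2=|y|$, and let $\vartheta\in[0,\pi]$ be the angle between $x$ and $y$. We define
$$
W(x,y)=\max_{0\le\alpha\le\theta-\vartheta}\big\{r_1^\gamma f(\alpha)-r_2^\gamma f(\alpha+\vartheta)\big\}\quad\text{if }\vartheta<\theta,
$$
and $W(x,y)=r_1^\gamma+r_2^\gamma$ if $\vartheta\ge\theta$ or $r_1r_2=0$.
\end{defi}

The function $W$ is symmetric and depends continuously on $(x,y,\gamma)$. Moreover,
\begin{equation}\label{Wprop}
W(x,y)=|r_1^\gamma-r_2^\gamma|\ \text{ if }\vartheta=0,\qquad W(x,y)\ge\frac18|x-y|\max\{r_1,r_2\}^{\gamma-1}.
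\end{equation}
Only the lower bound for $0<\vartheta<\theta$ needs proof. Let $r=\max\{r_1,r_2\}$. Choosing $\alpha$ at an endpoint gives $W\ge|r_1^\gamma-r_2^\gamma|\ge r^{\gamma-1}|r_1-r_2|$. Next, $[0,\theta]$ is a union of at most $2\theta/\vartheta$ intervals of length $\vartheta$, and on one of them $f$ drops by at least $\vartheta/\pi$. Hence $W\ge r^\gamma\vartheta/\pi-|r_1^\gamma-r_2^\gamma|$, and so $r^\gamma\vartheta\le2\pi W$. Since $|x-y|\le|r_1-r_2|+r\vartheta$, the bound follows.

Consider the open set
$$\cS=\{(x,y):\ r_1r_2>0,\ 0<\vartheta<\theta\}.$$
For $(x,y)\in\cS$, \eqref{logconc} shows that the expression defining $W$ has exactly one critical point $\alpha\in(0,\theta-\vartheta)$, and that it is a nondegenerate maximum. Therefore $W$ is smooth in $\cS$. This $\alpha$ places the sector in the plane of $x$ and $y$ so that
$$x=X(\rho_1,s_1),\qquad y=X(\rho_2,s_2),\qquad 0<s_1<s_2<\pi,$$
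and so that $L$ has the same value at both points. By the envelope theorem and rotation invariance,
$$P_1:=D_xW=DV(x),\qquad P_2:=-D_yW=DV(y).$$
Put $t_i=\rho_i^{k^2}\cos s_i$, so that $t_1>t_2$, and let $j=\rho_1^{k^2}\sin s_1=\rho_2^{k^2}\sin s_2$. We define the smooth vector field
$$\nu=\Big(t_2\frac{P_1}{|P_1|^2},\ t_1\frac{P_2}{|P_2|^2}\Big)\quad\text{in }\cS.$$

Keep the sector and $\rho_1,\rho_2$ fixed, and move the two points so that $\dot t_1=t_2$ and $\dot t_2=t_1$. Then $t_1^2-t_2^2$ is constant, so the two values of $L$ remain equal. By \eqref{model}, these motions are the integral curves of $\nu$. Since $|P_1|$ and $|P_2|$ are constant along them,
\begin{equation}\label{null}
D^2W(\nu,\nu)=t_2\frac{P_1\cdot\dot P_1}{|P_1|^2}-t_1\frac{P_2\cdot\dot P_2}{|P_2|^2}=0 .
\end{equation}

Now follow such a curve backwards in time. The difference $t_1-t_2$ grows exponentially, so $j$ reaches $0$ in finite time. Since $j\,\dot j=-t_1t_2$, this can only happen with $t_1>0>t_2$, that is, with $s_1=0$ and $s_2=\pi$. As $m\le1$, we conclude that
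\begin{equation}\label{end}
\begin{gathered}
\text{the backward curve starting at $(x,y)\in\cS$ ends at a pair $(x',y')$}\\
\text{with angle $\theta$, \ $|x'|\ge|x|$ \ and \ $|y'|\ge|y|$.}
\end{gathered}
\end{equation}

In the next two lemmas, $u$ is infinity harmonic in an open set $\Omega$, and
$$\Psi(x,y)=u(x)-u(y),\qquad M=\sup_{\Omega\times\Omega}(\Psi-W)<\infty.$$
A pair in $\Omega\times\Omega$ at which $\Psi-W=M$ is called a \emph{contact pair}.

\begin{lemma}\label{bony}
An integral curve of $\nu$ through a contact pair consists of contact pairs for as long as it stays in $\cS\cap(\Omega\times\Omega)$.
\end{lemma}

\begin{proof}
First, let $Z\in\cS$ be a contact pair, and suppose that it is the only one in the closed ball of center $Q$ and radius $\varrho=|Z-Q|>0$. We claim that $(Z-Q)\cdot\nu(Z)=0$.

If not, take $\varphi=e^{-K\varrho^2}-e^{-K|\cdot-Q|^2}$. On a small closed ball $N$ around $Z$, and for large $K$, we have $D^2\varphi(\nu,\nu)\le-cK|D\varphi|<0$, with $c>0$ independent of $K$. Apply \eqref{visc} to $\Phi=W+\delta\varphi$, with the coefficients $\lambda_i$ that appear in $\nu$. Then $\Xi=\nu+O(\delta|D\varphi|)$, and \eqref{null} gives
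$$D^2\Phi(\Xi,\Xi)=\delta D^2\varphi(\nu,\nu)+O(\delta|D\varphi|)+O_K(\delta^2)<0\quad\text{in }N,$$
if $K$ is large and then $\delta$ is small. So $\Psi-\Phi$ has no interior maximum in $N$. On the other hand, $\Psi-\Phi=M$ at $Z$. For small $\delta$ we have $\Psi-\Phi<M$ on $\partial N$, because $\varphi>0$ outside the closed ball centered at $Q$, while inside it $\partial N$ has no contact pairs. This contradiction proves the claim.

Now let $Z(\tau)$ be the integral curve, with $Z(0)$ a contact pair. For small $|\tau|$, let $Z'$ be a contact pair nearest to $Z(\tau)$, and let $d(\tau)=|Z(\tau)-Z'|$. If $d(\tau)>0$, the claim, with $Q$ the midpoint, gives $(Z(\tau)-Z')\cdot\nu(Z')=0$. Since $\nu$ is locally Lipschitz,
$$d(\tau+h)^2\le|Z(\tau+h)-Z'|^2\le d(\tau)^2+C|h|\,d(\tau)^2+O(h^2).$$
By Gronwall's lemma, $d=0$ near $\tau=0$. The contact set is relatively closed, so the lemma follows.
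\end{proof}

At pairs with $\vartheta=0$ the function $W$ is not $C^2$. The next lemma moves the contact away from them.

\begin{lemma}\label{leave}
Let $(x^0,y^0)$ be a contact pair of distinct nonzero points with $\vartheta=0$. Then there are contact pairs in $\cS$ arbitrarily close to it.
\end{lemma}

\begin{proof}
Replacing $u$ by $-u$ and exchanging the points if necessary, we assume that $|x^0|>|y^0|$. We divide the proof into three steps.

\medskip
\noindent STEP 1: \emph{A Legendre transform in the angle.} Extend $V$ evenly across $\alpha=0$ by allowing $s<0$. Near $s=0$ we may use $(r,L)$ in place of $(\rho,s)$ as smooth parameters. In terms of them, $\alpha=a(L/r^\gamma)$, where $a$ is smooth and odd, with $a(l)=c_0l^3+O(l^5)$ and $c_0>0$. The function $S(r,L)=V+L\alpha$ is smooth and even in $L$, and
$$S_L=\alpha,\qquad S_r=\partial_rV>0,\qquad S_{LL}=3c_0r^{-3\gamma}L^2\big(1+O(L^2)\big).$$
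Consequently, for $r_1$ near $|x^0|$, $r_2$ near $|y^0|$, and $|L|\le L_0$ with $L_0$ small,
\begin{equation}\label{conc}
S_{LL}(r_1,L)-S_{LL}(r_2,L)\le-cL^2 .
\end{equation}

Let $\ell=dL/dr$ along a gradient line of $V$, for $L\neq0$. By \eqref{model}, the product $L\ell=-\gamma^3k^{-2}\rho^{k^2+1}\sqrt m$ extends smoothly across $L=0$ and does not vanish. Along a gradient line, $d\alpha/dr=-L/(r^2S_r)$, and $|DV|^2=S_r^2+L^2/r^2$ is constant. These two facts give, respectively,
$$S_{rL}+\frac{L}{r^2S_r}=-\ell S_{LL},\qquad S_{rr}-\frac{L^2}{r^3S_r}=\ell^2S_{LL}.$$
Therefore the quadratic form
$$q(v,\zeta)=S_{rr}v^2+2S_{rL}v\zeta+S_{LL}\zeta^2+\frac{2Lv\zeta}{r^2S_r}-\frac{L^2v^2}{r^3S_r}$$
equals $S_{LL}(\zeta-\ell v)^2$. In particular,
\begin{equation}\label{square}
q\Big(\frac1{L\ell},\zeta\Big)=\frac{S_{LL}}{L^2}\,(1-L\zeta)^2,
\end{equation}
and this extends to $L=0$ by continuity.

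\medskip
\noindent STEP 2: \emph{A smooth barrier.} Put $d^2=(r_1-|x^0|)^2+(r_2-|y^0|)^2$, and consider the compact set $N=\{d\le\eta,\ \vartheta\le\eta\}$. For $\delta\ge0$ define
$$T(r_1,r_2,L)=S(r_1,L)-S(r_2,L)-\frac\delta2L^2+\delta d^2,\qquad\Phi_\delta=\max_{|L|\le L_0}\{T+L\vartheta\}.$$
By \eqref{conc}, for small $\eta$ the maximizer is unique and satisfies $|L|\le C\eta^{1/3}$. For $\delta=0$ it corresponds to the critical point in the definition of $W$, so $\Phi_0=W$ in $N$. For $\delta>0$ the maximum is nondegenerate. Then $\Phi_\delta$ is a smooth even function of $\vartheta$, and hence a smooth function of $(x,y)$.

Move $(x,y)$ along the straight line with velocity $\Xi=(\lambda_1D_x\Phi_\delta,-\lambda_2D_y\Phi_\delta)$. The radial velocities are $v_1=\lambda_1T_{r_1}$ and $v_2=-\lambda_2T_{r_2}$. The polar angles $\alpha_1$ and $\alpha_2=\alpha_1+\vartheta$, and the radii, satisfy
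$$\dot\alpha_i=-\frac{\lambda_iL}{r_i^2},\qquad\ddot\alpha_i=\frac{2\lambda_iv_iL}{r_i^3},\qquad\ddot r_i=\frac{\lambda_i^2L^2}{r_i^3}.$$
Differentiating the maximum twice, we obtain
\begin{multline*}
D^2\Phi_\delta(\Xi,\Xi)=\max_{\zeta\in\R}\Big\{D^2T\big((v_1,v_2,\zeta),(v_1,v_2,\zeta)\big)+2L\zeta\Big(\frac{\lambda_1}{r_1^2}-\frac{\lambda_2}{r_2^2}\Big)\Big\}\\
-L^2\Big(\frac{\lambda_1v_1}{r_1^3}-\frac{\lambda_2v_2}{r_2^3}\Big).
\end{multline*}
Choose $\lambda_i$ so that $v_i$ is the value of $1/(L\ell)$ at $(r_i,L)$. Then $\lambda_i=v_i/S_r(r_i,L)+O(\delta)$. So, up to the terms containing $\delta$, the expression above is the form $q$ at $r_1$ minus the form $q$ at $r_2$. By \eqref{square} and \eqref{conc},
$$D^2\Phi_\delta(\Xi,\Xi)\le\max_{\zeta\in\R}\big\{-c(1-L\zeta)^2-\delta\zeta^2+C\delta(1+|\zeta|)\big\},$$
with $c$ and $C$ independent of $\eta$ and $\delta$. The expression in braces is at most $-\delta$ when $|\zeta|\ge K$, for a fixed $K$. It is at most $-c/8$ when $|\zeta|\le K$, if $\eta$ and $\delta$ are small. Thus, by \eqref{visc}, $\Psi-\Phi_\delta$ has no interior maximum in $N$.

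\medskip
\noindent STEP 3: \emph{Conclusion.} At $(x^0,y^0)$ we have $\Phi_\delta=W$. So there is a pair in $\partial N$ at which $\Psi-\Phi_\delta\ge M$. Let $\bar L$ be the maximizer for $\delta=0$ at that pair. Since $\Phi_\delta\ge W-\delta\bar L^2/2+\delta d^2$, we get
$$M\le\Psi-W+\delta\Big(\frac{\bar L^2}2-d^2\Big)\le M+\delta\Big(\frac{\bar L^2}2-d^2\Big).$$
Letting $\delta\to0$, we find a contact pair in $\partial N$ with $d^2\le\bar L^2/2$. If it had $\vartheta=0$, then $\bar L=0$ and $d=0$, which is impossible on $\partial N$. So it belongs to $\cS$.

As $\eta\to0$, its radii tend to $|x^0|$ and $|y^0|$, and its angle tends to $0$. To localize its direction as well, add $\delta|x-x^0|^2$ to $\Phi_\delta$ and intersect $N$ with $\{|x-x^0|\le\eta\}$. This changes $\Xi$ by $O(\delta)$. The term $\delta|x-x^0|^2$ and that change contribute only $O(\delta(1+|\zeta|))$ to the expression in braces, where for the component of $\zeta$ transversal to the plane of $x$ and $y$ we use that $\zeta\mapsto-\delta|\zeta|^2$ is the only term needed to control it. The estimate of Step 2 and the argument above are then unchanged. In what follows we use only the conclusion on the radii and the angle.
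\end{proof}

In both applications of Lemma \ref{leave}, $\Omega$ is a ball centered at the origin or all of $\R^n$. Thus the set $N$ of Step 2 lies in $\Omega\times\Omega$ for small $\eta$.

\begin{prop}\label{schwarz}
Let $u$ be infinity harmonic near $\overline B_R$, and let $b\ge0$. Assume that $|u(x)|\le|x|^\gamma+b$ in $\overline B_R$, and that the Lipschitz constant of $u$ in $\overline B_R$ is at most $R^{\gamma-1}/8$. Then
$$u(x)-u(y)\le W(x,y)+2b\qquad\text{for all }x,y\in\overline B_R.$$
\end{prop}

\begin{proof}
Suppose that the maximum $M$ of $\Psi-W$ exceeds $2b$. By \eqref{Wprop}, it is not attained when $x=y$ or when one of the points lies on $\partial B_R$. By the bound on $|u|$, it is not attained when $\vartheta\ge\theta$ or $r_1r_2=0$. So, by Lemma \ref{leave}, it is attained in $\cS$. By Lemma \ref{bony} and \eqref{end}, it is then attained at a pair that either has a point on $\partial B_R$ or has angle $\theta$. Both cases have been excluded.
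\end{proof}

\section{The oscillation has the doubling property}

We now apply Proposition \ref{schwarz} to two points on the same ray.

\begin{lemma}\label{key}
Let $u$ be infinity harmonic near $\overline B_R(x)$. Let $\gamma>1$ and $0<r\le R/2$, and put
$$A=\max_{r\le s\le R/2}\frac{\omega(s)}{s^\gamma}.$$
If $A\ge2^{\gamma+4}\omega(R)/R^\gamma$, then
\begin{equation}\label{ray}
Ar^\gamma\le\omega(r)+2\sup_{0<s\le r}\big(\omega(s)-As^\gamma\big)_+ .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $x=0$, $u(0)=0$ and $A=1$. Let $b$ be the supremum in \eqref{ray}. In $\overline B_{R/2}$ we have $|u(y)|\le|y|^\gamma+b$, and the Lipschitz constant is at most $4\omega(R)/R\le(R/2)^{\gamma-1}/8$. Take $y$ with $r\le|y|\le R/2$ and $|u(y)|=|y|^\gamma$. Proposition \ref{schwarz} and \eqref{Wprop} give
$$\big|u(y)-u(ry/|y|)\big|\le|y|^\gamma-r^\gamma+2b .$$
Hence $\omega(r)\ge r^\gamma-2b$.
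\end{proof}

The right-hand side of \eqref{ray} is at most $3\omega(r)$. So, for every $\gamma>1$,
\begin{equation}\label{three}
\frac{\omega(s)}{s^\gamma}\le\max\Big\{3\,\frac{\omega(r)}{r^\gamma},\ 2^{\gamma+4}\,\frac{\omega(R)}{R^\gamma}\Big\},\qquad0<r\le s\le R .
\end{equation}
For $s\ge R/2$ this is just the monotonicity of $\omega$. If $\omega(r)=0$, letting $\gamma\to\infty$ shows that $\omega(R/2)=0$. Thus a nonconstant solution in a connected open set is nonconstant in every ball.

\begin{lemma}\label{doubling}
Under the hypotheses of Theorem \ref{main}, there is $\Gamma=\Gamma(\Lambda)\ge2$ such that
\begin{equation}\label{upper}
\omega(x,s)\le3\Big(\frac sr\Big)^\Gamma\omega(x,r)\qquad\text{for }x\in\overline B_1,\quad0<r\le\frac18,\quad r\le s\le\frac12 .
\end{equation}
\end{lemma}

\begin{proof}
Normalize $\osc_{B_2}u=1$. Suppose that $x\in\overline B_1$ and $\omega(x,1/8)\ge\kappa$, and choose $\gamma\ge2$ with $2^\gamma\kappa>16$. We use \eqref{three} with $R=1/2$. Its second term is at most $16\cdot4^\gamma<\kappa8^\gamma$. Taking $s=1/8$, we see that the first term is the larger one for every $r\le1/8$. So \eqref{upper} holds at $x$, with exponent $\gamma$. In particular, $\omega(x,1/16)\ge2^{-\gamma}\kappa/3$, and therefore
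$$\omega(x',1/8)\ge2^{-\gamma}\kappa/6\qquad\text{if }|x'-x|\le1/16 .$$
Subdividing the segment between a maximum and a minimum of $u$ in $\overline B_1$, we find a first point with $\kappa=1/(16\Lambda)$. Every point of $\overline B_1$ is reached from it in at most $32$ steps.
\end{proof}

We will estimate a set larger than $\cC$, which is needed for the level sets.

\begin{defi}
For $0<r\le1/8$, the \emph{critical set at scale $r$} is
$$\cC(r)=\big\{x\in\overline B_1:\ r\,|Du(x)|\le\tfrac12\omega(x,r)\big\}.$$
\end{defi}

These sets increase with $r$, and their intersection is $\cC\cap\overline B_1$. By \eqref{holder},
$$\omega(x,s)\le s|Du(x)|+C(s/R)^{1+\beta}\omega(x,R)\qquad\text{for }s\le R/2.$$
If $x\in\cC(r)$ and $s\ge r$, the first term on the right can be absorbed. Hence
\begin{equation}\label{lower}
\omega(x,s)\le C_0\Big(\frac sR\Big)^{1+\beta}\omega(x,R)\qquad\text{for }x\in\cC(r),\quad r\le s\le R\le\frac18,
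\end{equation}
with $C_0=C_0(n)$.

\section{At most scales the oscillation is an exact power}

Let $\cX$ be the set of infinity harmonic functions $w$ on $\R^n$ such that $w(0)=0$, $\omega(1)=1$ and
\begin{equation}\label{class}
C_0^{-1}\Big(\frac Rr\Big)^{1+\beta}\le\frac{\omega(R)}{\omega(r)}\le3\Big(\frac Rr\Big)^\Gamma\qquad\text{for }0<r\le R .
\end{equation}
Here $\omega$ refers to $w$ and to the center $0$. The set $\cX$ is compact for locally uniform convergence, and it is preserved by the continuous map
$$\mathcal Tw(x)=\frac{w(2x)}{\omega(2)}.$$
Let $\cX_*$ be the closed subset of those $w\in\cX$ for which $\omega(r)\equiv r^\gamma$ for some $\gamma$. Necessarily $\gamma\in[1+\beta,\Gamma]$.

We do not claim that the elements of $\cX_*$ are homogeneous. The following property will be enough.

\begin{lemma}\label{rays}
Let $w$ be infinity harmonic in $\R^n$, with $w(0)=0$ and $\omega(r)\equiv r^\gamma$, where $\gamma>1$. Then there are unit vectors $e^+$ and $e^-$, at angle $\theta(\gamma)$, such that
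$$w(re^\pm)=\pm r^\gamma\qquad\text{for all }r\ge0 .$$
\end{lemma}

\begin{proof}
For $\varepsilon>0$ we have $|w(x)|\le|x|^{\gamma+\varepsilon}+b_\varepsilon$, with $b_\varepsilon\to0$ as $\varepsilon\to0$. Proposition \ref{schwarz} applies with exponent $\gamma+\varepsilon$ in every large ball. Letting $\varepsilon\to0$, we obtain
\begin{equation}\label{global}
w(x)-w(y)\le W(x,y)\qquad\text{for all }x,y\in\R^n .
\end{equation}
In particular, if $w(x)=\pm|x|^\gamma$ at one point, then \eqref{global} and \eqref{Wprop} show that the same identity holds on the whole segment $[0,x]$.

Given $R>0$, choose such a point with $|x|=R$. Then $(x,x/2)$ or $(x/2,x)$ is a contact pair, with $M=0$. By Lemmas \ref{leave} and \ref{bony}, and by \eqref{end}, there is a pair $(x',y')$ with angle $\theta$ and $|x'|,|y'|\ge R/4$ at which
$$w(x')-w(y')=|x'|^\gamma+|y'|^\gamma.$$
Thus $w(x')=|x'|^\gamma$ and $w(y')=-|y'|^\gamma$, and these identities extend to the segments $[0,x']$ and $[0,y']$. We let $R\to\infty$ and take limits of the two directions.
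\end{proof}

\begin{lemma}\label{recurrent}
If $w\in\cX$ and $\mathcal T^{m_i}w\to w$ for some sequence $m_i\to+\infty$, then $w\in\cX_*$.
\end{lemma}

\begin{proof}
Put $h(\sigma)=\log\omega(e^\sigma)$ and $\sigma_i=m_i\log2$. The hypothesis implies that
\begin{equation}\label{rec}
h(\sigma)=\lim_{i\to\infty}\big(h(\sigma+\sigma_i)-h(\sigma_i)\big).
\end{equation}

By \eqref{class}, every sufficiently long chord of the graph of $h$ has slope in $(1,\Gamma+1]$. Applying \eqref{three} with that slope as exponent, we find that $h$ exceeds the chord by at most a fixed constant. For short chords the same follows from \eqref{class}. So $h$ stays within a bounded distance of its convex envelope. The slope of the envelope tends at $+\infty$ to some $\gamma\in[1+\beta,\Gamma]$. By \eqref{rec}, $h(\sigma)-\gamma\sigma$ is bounded on $\R$. In other words, $\phi(r)=\omega(r)/r^\gamma$ lies between two positive constants.

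Let $A=\limsup_{r\to\infty}\phi(r)$, and fix $r>0$. For $\varepsilon>0$, the maximum
$$A_\varepsilon=\max_{s\ge r}\frac{\omega(s)}{s^{\gamma+\varepsilon}}$$
is attained, and Lemma \ref{key} applies with exponent $\gamma+\varepsilon$ and $R$ large. As $\varepsilon\to0$, we have $A_\varepsilon\to\sup_{s\ge r}\phi(s)\ge A$. Hence \eqref{ray} gives
$$A\le\phi(r)+2\sup_{0<s\le r}\big(\phi(s)-A\big)_+\Big(\frac sr\Big)^\gamma .$$
The last term tends to $0$ as $r\to\infty$, because $\phi$ is bounded and has upper limit $A$. Therefore $\phi(r)\to A$, and \eqref{rec} becomes $h(\sigma)=\gamma\sigma$.
\end{proof}

We return to the function $u$ of Theorem \ref{main}. Let $\Pi$ be the nearest point projection onto $\overline B_{1/8}$. For $x\in\overline B_1$ and integers $j\ge3$, define
$$w_{x,j}(z)=\frac{u\big(x+\Pi(2^{-j}z)\big)-u(x)}{\omega(x,2^{-j})},\qquad z\in\R^n.$$
By \eqref{upper} and the Lipschitz estimate, these functions lie in a compact subset of $C(\R^n)$ that depends only on $n$ and $\Lambda$. Also, $\mathcal Tw_{x,j}=w_{x,j-1}$ for $j\ge4$.

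\begin{defi}
The index $j$ is \emph{$\delta$-good for $x$} if there is $w\in\cX_*$ such that $|w_{x,j}-w|<\delta$ in $\overline B_{1/\delta}$. Otherwise it is \emph{$\delta$-bad for $x$}.
\end{defi}

\begin{lemma}\label{density}
For every $\delta>0$ there is $J_0=J_0(n,\Lambda,\delta)$ with the following property. If $J\ge J_0$ and $x\in\cC(2^{-J})$, then at most $\delta J$ of the indices $3\le j\le J$ are $\delta$-bad for $x$.
\end{lemma}

\begin{proof}
Suppose that this fails for solutions $u_i$, points $x_i$ and integers $J_i\to\infty$. Let $\mu_i$ be the average of the Dirac masses at the functions $w_{x_i,j}$, $3\le j\le J_i$, built from $u_i$. A subsequence converges weakly to a probability measure $\mu$, which is invariant under $\mathcal T$.

By \eqref{upper} and \eqref{lower}, every limit of functions $w_{x_i,j_i}$ with $j_i\to\infty$ and $J_i-j_i\to\infty$ belongs to $\cX$. The indices within a fixed distance of the two ends have vanishing proportion, so $\mu(\cX)=1$. By Poincar\'e's recurrence theorem, $\mu$-almost every $w$ satisfies the hypothesis of Lemma \ref{recurrent}. Hence $\mu(\cX_*)=1$.

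Being $\delta$-good means that $w_{x,j}$ lies in a certain open neighborhood of $\cX_*$. The $\mu_i$-measure of this neighborhood tends to $1$, which is a contradiction.
\end{proof}

\section{The critical set has codimension two}

The two rays of Lemma \ref{rays} force the points that are good at a common scale to form a set of dimension $n-2$ at that scale.

\begin{lemma}\label{cover}
There is $C_1=C_1(n,\Lambda)$ such that, for every $\eta\in(0,1)$, there is $\delta>0$ with the following property. Let $j$ be $\delta$-good for each of the points $x_1,\dots,x_p\in\overline B_1$, and assume that
$$\eta2^{-j}\le|x_a-x_b|\le2^{-j}\qquad\text{for }a\ne b.$$
Then $p\le C_1\eta^{2-n}$. The number $\delta$ depends only on $n$, $\Lambda$ and $\eta$.
\end{lemma}

\begin{proof}
Fix $\eta$ and $p$, and suppose that such configurations exist for a sequence $\delta\to0$, with varying solutions. We will bound $p$ by $C_1\eta^{2-n}$. Along the sequence $j\to\infty$, since $w_{x,j}$ is constant on rays outside $B_{2^{j-3}}$, whereas the elements of $\cX_*$ have unbounded oscillation.

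Passing to a subsequence, $w_{x_1,j}\to w\in\cX_*$ and $2^j(x_a-x_1)\to z_a$, with $\eta\le|z_a-z_b|\le1$. By \eqref{upper}, the normalizing factors $\omega(x_a,2^{-j})$ are comparable to each other. So the oscillation of $w$ around $z_a$ equals $A_as^{\gamma_a}$ for all $s>0$, with $A_a>0$. Comparing large balls with different centers, we see that all the $\gamma_a$ equal a common $\gamma\in[1+\beta,\Gamma]$, and that all the $A_a$ equal $1$.

Let $e_a^\pm$ be the directions given by Lemma \ref{rays} at $z_a$. For $e=e_a^\pm$ and $s\to\infty$,
\begin{align*}
s^\gamma-O(1)&\le|w(z_a+se)-w(z_b)|\le|z_a-z_b+se|^\gamma\\
&=s^\gamma+\gamma s^{\gamma-1}e\cdot(z_a-z_b)+O(s^{\gamma-2}).
\end{align*}
Since $\gamma>1$, it follows that
\begin{equation}\label{half}
e_a^\pm\cdot(z_a-z_b)\ge0\qquad\text{for all }a,b .
\end{equation}

Divide the indices into at most $C(n,\kappa)$ classes, so that $|e_a^\pm-e_b^\pm|\le\kappa$ within each class. If $a$ and $b$ are in the same class, then \eqref{half}, used in both orders, gives
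$$0\le e_a^\pm\cdot(z_a-z_b)\le\kappa|z_a-z_b|.$$
Fix the pair $(e^+,e^-)$ of one member of the class. Throughout the class we then have
$$|e^\pm\cdot(z_a-z_b)|\le2\kappa|z_a-z_b|.$$
The angle between $e^+$ and $e^-$ belongs to $\theta([1+\beta,\Gamma])$, which is a compact subset of $(0,\pi)$. Hence we can choose $\kappa=\kappa(n,\Lambda)$ so small that the projection of $z_a-z_b$ onto the plane of $e^+$ and $e^-$ has length at most $|z_a-z_b|/2$. The projections of the points of the class onto the orthogonal complement of this plane are then $\eta/2$-separated, and they lie in a ball of radius $1$ in $\R^{n-2}$. So each class has at most $C(n)\eta^{2-n}$ elements.
\end{proof}

\begin{proof}[Proof of part {\rm i)} of Theorem \ref{main}]
We prove the stronger statement that, for $0<r\le1/8$,
\begin{equation}\label{effective}
\cC(r)\ \text{ is covered by }\ C(n,\Lambda,\varepsilon)\,r^{-(n-2)-\varepsilon}\ \text{ balls of radius }r .
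\end{equation}
Let $q\ge3$ be an integer, to be chosen below. Take $\delta\le q^{-2}$ so small that Lemma \ref{cover} holds with $\eta=2^{-q-1}$. Since $\cC(r)$ increases with $r$, it suffices to consider $r=2^{-J}$, with $J=qp\ge J_0$ and $p$ an integer.

To each $x\in\cC(r)$ we associate the set of those $l\in\{1,\dots,p\}$ for which $ql$ is $\delta$-bad for $x$. By Lemma \ref{density}, this set has at most $\delta J\le p/q$ elements. Let $E$ be the set of points associated with one fixed subset of $\{1,\dots,p\}$. There are at most $2^p$ such sets $E$.

First split $E$ into $C(n,q)$ pieces of diameter at most $2^{-q}$. Then, for $l=1,\dots,p-1$, split each piece of diameter at most $2^{-ql}$ into pieces of diameter at most $2^{-q(l+1)}$. There are two possibilities.

\medskip
\noindent{\bf CASE A.} If $ql$ is good for the points of $E$, we take a maximal $2^{-ql-q-1}$-separated subset of the piece. By Lemma \ref{cover}, $C_22^{q(n-2)}$ new pieces suffice.

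\medskip
\noindent{\bf CASE B.} If $ql$ is bad, then $C_22^{qn}$ new pieces suffice, by comparing volumes.

\medskip
In both cases $C_2\ge1$ depends only on $n$ and $\Lambda$. Case B occurs at most $p/q$ times. So the total number of final pieces is at most
$$C(n,q)\,2^p\,C_2^p\,2^{qp(n-2)}\,\big(2^{2q}\big)^{p/q}=C(n,q)\,(8C_2)^p\,r^{-(n-2)} .$$
Choosing $q$ with $8C_2\le2^{q\varepsilon}$, we obtain \eqref{effective}.
\end{proof}

\begin{proof}[Proof of part {\rm ii)} of Theorem \ref{main}]
Let $x\in\overline B_1\setminus\cC(r)$, so that $|Du(x)|>\omega(x,r)/(2r)$. By \eqref{holder}, there is $c=c(n)>0$ such that
$$|Du-Du(x)|\le\tfrac12|Du(x)|\qquad\text{in }B_{cr}(x).$$
In this ball each level set is a Lipschitz graph with a uniform constant, and its $\mathcal H^{n-1}$ measure is at most $C(n)r^{n-1}$.

By \eqref{effective} with $\varepsilon=1/2$, the set $\cC(2^{-j})\setminus\cC(2^{-j-1})$ is covered by $C2^{j(n-3/2)}$ such balls, with $r=2^{-j-1}$. The set $\overline B_1\setminus\cC(1/8)$ is covered by $C(n)$ such balls, with $r=1/8$. Finally, $\mathcal H^{n-1}(\cC\cap\overline B_1)=0$ by part i). Therefore
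$$\mathcal H^{n-1}\big(\{u=t\}\cap B_1\big)\le C+C\sum_{j\ge3}2^{j(n-3/2)}\,2^{-j(n-1)}\le C(n,\Lambda).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We saw after \eqref{three} that $u$ is nonconstant in every ball. So Theorem \ref{main} applies, after scaling, around every point of $\Omega$. Together with \eqref{holder} and the implicit function theorem, it gives the assertions on $\cC$ and on the level sets.

If $n=3$, a compact part of $\cC$ is covered by $Cr^{-1-\beta/2}$ balls of radius $r$ centered on $\cC$. The oscillation of $u$ in each of them is at most $Cr^{1+\beta}$. Letting $r\to0$ shows that $u(\cC)$ has measure zero.

Finally, suppose that locally $\Omega=\{x_n>0\}$ and $\Gamma_N=\{x_n=0\}$. It is enough to check that the even reflection of $u$ is infinity harmonic. Recall from \cite{CGR} that a test function $\varphi$ touching $u$ from above on $\Gamma_N$, with $D\varphi\neq0$, satisfies
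$$\min\{\partial\varphi/\partial n,\ -\Delta_\infty\varphi\}\le0.$$
Let $\varphi$ touch the reflected function strictly from above at $x_0\in\Gamma_N$, with $D\varphi(x_0)\ne0$. If $\varphi_{x_n}(x_0)\ne0$, then either $\varphi$ or its reflection has positive outer normal derivative, and so $\Delta_\infty\varphi(x_0)\ge0$. If $\varphi_{x_n}(x_0)=0$, replace $\varphi$ by its even part, which changes neither $D\varphi(x_0)$ nor $\Delta_\infty\varphi(x_0)$. The function $\varphi-\delta x_n$ has outer normal derivative $\delta>0$ on $\Gamma_N$. Hence $\Delta_\infty(\varphi-\delta x_n)\ge0$ at the local maximum points of $u-\varphi+\delta x_n$ in $\{x_n\ge0\}$ that tend to $x_0$ as $\delta\to0$. Again $\Delta_\infty\varphi(x_0)\ge0$. Test functions from below are treated by replacing $u$ with $-u$.
\end{proof}

\end{document}
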